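\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\title{\textbf{The End State of the Superradiant Instability of\\ De Sitter-Reissner-Nordstr\"om Black Holes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the outcome of the superradiant instability of De Sitter-Reissner-Nordstr\"om black holes for the spherically symmetric Einstein-Maxwell-charged Klein-Gordon system, when the cosmological horizon has radius larger than $\Lambda^{-1/2}$. For every charge and every positive mass of the field, an unstable black hole loses a definite amount of charge and mass under generic, arbitrarily small perturbations. It then converges to another black hole, with no hair and no growing spherical mode. At weak coupling we compute the final black hole, and we show that a massless field discharges a small black hole completely.
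\end{abstract}

\section{Introduction}

The stability theory of black holes with cosmological constant $\Lambda>0$ rests on the study of linear waves. Resonance expansions such as that of Bony-H\"afner \cite{BoHa} give exponential decay. Hintz-Vasy \cite{HV} and Hintz \cite{Hi18} turned decay of this kind into the nonlinear stability of slowly rotating De Sitter-Kerr and De Sitter-Kerr-Newman spacetimes. The linear theory has recently reached large angular momenta \cite{Hi26} and large field charges \cite{Ga}. In all these results no mode grows. Much less is known about what the Einstein equations do when one does.

Growing modes are produced by superradiance, the extraction of energy from a rotating or charged black hole; see \cite{SR} for the Kerr metric. A charged Klein-Gordon field on the De Sitter-Reissner-Nordstr\"om metric is a spherically symmetric example which needs no reflecting boundary. Besset \cite{Be} proved that its local energy decays exponentially if the product of the two charges is small compared to the mass of the field. Outside this regime the field can grow. The instability was found numerically in \cite{Zh,KZ} and computed perturbatively in \cite{DRS}. It was proved by Besset-H\"afner \cite{BeHa}, who observed that it points to an instability of the coupled Einstein-Maxwell-scalar system.

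What does the unstable black hole become? In a cavity or in anti-de Sitter space, simulations end with a hairy black hole \cite{SG,BGL}. For $\Lambda>0$ there is no static charged hair \cite{AL}. The simulations of He, Chen, Tian, Zhang and Zhang \cite{He} indicate instead that the field carries part of the charge away and then dissipates.

We prove this in spherical symmetry, in three theorems.
\begin{itemize}
\item For every field charge and every positive field mass, all data in an explicit class, with no smallness assumption, converge to a subextremal De Sitter-Reissner-Nordstr\"om black hole (Theorem \ref{thmA}).
\item Generically the limit has no growing spherical mode. An unstable black hole therefore discharges by an amount which stays bounded below as the perturbation tends to zero (Theorem \ref{thmB}).
\item At weak coupling the final mass and charge are given by an explicit integral law. The black hole overshoots the threshold of instability (Theorem \ref{thmC}).
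\end{itemize}
As far as we know, the end state of a superradiant instability had so far been obtained only by numerical or heuristic methods.

We use Bondi coordinates, following Christodoulou \cite{Ch} and, for $\Lambda>0$, Costa-Alho-Nat\'ario \cite{CAN}. The monotonicity of the Hawking mass and the red-shift effect are the basic tools, as in \cite{DR,HS}. The main difficulty is that the solution leaves every small neighbourhood of the initial black hole, and that the charge can destroy the red-shift at the event horizon. We start instead from the cosmological horizon, where the red-shift always has a good sign. It yields compactness and forces every limit to be static. We transport this information inwards and recover the event horizon last, by a nonlinear red-shift inequality. The generic statement uses a classical invariant cone argument, with two norms in the manner of Lasota-Yorke \cite{LY}.

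Our results have three limitations. They are spherically symmetric. They assume that the radius $b$ of the cosmological horizon satisfies $\Lambda b^2>1$; this covers the whole range $9\Lambda M^2<1$ of \cite{Be}. Massless fields are treated only at weak coupling.

\paragraph{Organization of the paper.} Section \ref{s2} writes the equations as a dynamical system and introduces resonances. The theorems are stated in Section \ref{s3}. Section \ref{s4} contains the estimates for large data, and Sections \ref{s5} to \ref{s7} prove the three theorems. The local theory is in the appendix.

\paragraph{Notations.} A prime denotes $\partial_r$ and a dot denotes $d/dt$. The positive constants $C$ (large) and $\kappa$ (small) may change from line to line. A property is \emph{generic} if it holds outside a meagre set. We set $h(r)=r-r^3/3$.

\section{Functional framework}\label{s2}

\subsection{The field equations and the black holes}

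The unknowns are a metric $g$ of signature $(-,+,+,+)$, a real one-form $A$ and a complex function $\phi$. Let $q\in\R$, $m\ge0$, $\mathsf F=dA$ and $D=\nabla-iqA$. The equations are
\begin{gather*}
\mathrm{Ric}-\tfrac12Rg+\Lambda g=2T,\qquad \nabla^\mu\mathsf F_{\mu\nu}=q\,\Im(\phi\overline{D_\nu\phi}),\qquad D^\mu D_\mu\phi=m^2\phi,\\
T_{\mu\nu}=\mathsf F_{\mu\lambda}\mathsf F_\nu{}^\lambda-\tfrac14g_{\mu\nu}\mathsf F_{\lambda\rho}\mathsf F^{\lambda\rho}+\Re(D_\mu\phi\overline{D_\nu\phi})-\tfrac12g_{\mu\nu}\big(D^\lambda\phi\overline{D_\lambda\phi}+m^2|\phi|^2\big).
\end{gather*}
By scaling we take $\Lambda=1$. The De Sitter-Reissner-Nordstr\"om solution is
\[
g=-F\,d\tau^2+F^{-1}dr^2+r^2g_{\mathbb S^2},\quad A=\frac Qr\,d\tau,\quad\phi=0,\qquad F=1-\frac{2M}r+\frac{Q^2}{r^2}-\frac{r^2}3 .
\]
Let $0<a<b$ be the two largest zeros of $F$, the radii of the event and cosmological horizons. With $\mathcal Q(a,b)=ab\big(1-\frac13(a^2+ab+b^2)\big)$ we have
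\begin{equation}\label{FQ}
F(r)=\frac{b-r}{r^2b}\big(Q^2-\mathcal Q(r,b)\big),\qquad Q^2=\mathcal Q(a,b),\qquad 2M=(a+b)\Big(1-\frac{a^2+b^2}3\Big).
\end{equation}
Set $\Delta(a,b)=3a^2+2ab+b^2-3$. Then
\begin{equation}\label{Delta}
F'(a)=\frac{b-a}{3a^2}\Delta(a,b),\quad \partial_a(Q^2)=b\,\partial_a(2M)=-\frac b3\Delta(a,b),\quad\partial_b(Q^2)=a\,\partial_b(2M)=-\frac a3\Delta(b,a).
\end{equation}
The black hole is subextremal if $\Delta(a,b)>0$. When $a$ and $b$ grow, this condition is preserved and $M$, $|Q|$ decrease. We consider subextremal black holes with $b>1$. They satisfy $a<1$, because $aF'(a)=1-Q^2/a^2-a^2$. If $9M^2<1$ then $F(1)>0$, so $b>1$.

\subsection{The reduced equations}

Fix $r_1\in(0,1)$. We call $I_-=[r_1,1]$ the \emph{inner zone} and $I_+=[1,2]$ the \emph{outer zone}, and set $\sigma=\pm1$ on $I_\pm$. Each time slice consists of the ingoing and outgoing null cones issued from a sphere of $\Gamma=\{r=1\}$:
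\[
g=-N^2f\,dt^2-2\sigma N\,dt\,dr+r^2g_{\mathbb S^2},\qquad A=\alpha\,dt,\qquad N=1\text{ and }\alpha=0\text{ on }\Gamma .
\]
Here $f=g(\nabla r,\nabla r)$. We set
\begin{gather*}
c=-\tfrac12\sigma Nf,\qquad L=\partial_t+c\,\partial_r,\qquad D_L=L-iq\alpha,\\
K=1-r^2-\frac{Q^2}{r^2}-m^2r^2|\phi|^2,\qquad\gamma=-\frac{\sigma NK}{2r}.
\end{gather*}
The integral curves of the null field $L$ are called \emph{characteristics}. A \emph{state} is an element
\[
x=(p,\phi_0,Q_0,f_0)\in X:=\big(C^\infty(I_-)\oplus C^\infty(I_+)\big)\oplus\C\oplus\R\oplus\R .
\]
We write $p_\pm=p(1^\pm)$. The norm $\|\cdot\|_k$ is the $C^k$ norm on both zones plus the norm of any finite-dimensional components. These norms make $X$ a Fr\'echet space. A state determines the fields on a slice by the radial equations
\begin{equation}\label{R}
\begin{gathered}
\phi'=p,\qquad N'=rN|p|^2,\qquad Q'=\sigma qr^2\Im(\bar\phi p),\qquad\alpha'=-NQ/r^2,\\
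(rNf)'=NK,\qquad\theta'=-cp+\tfrac12N\big(iqQ/r-\sigma m^2r\big)\phi ,
\end{gathered}
\end{equation}
with $(\phi,N,Q,\alpha,f)=(\phi_0,1,Q_0,0,f_0)$ at $r=1$ and $\theta(1^\pm)=\mp\frac12f_0p_\mp$. Note that $\gamma=(rc)'/r$. The evolution equations are
\begin{gather}
(D_L+\gamma)p=S:=-\theta/r^2-\tfrac12N\big(iqQ/r^2+\sigma m^2\big)\phi,\label{E}\\
\dot\phi_0=\tfrac12f_0(p_+-p_-),\qquad\dot Q_0=\tfrac12qf_0\Im\big(\bar\phi_0(p_++p_-)\big),\qquad\dot f_0=\tfrac12f_0^2\big(|p_-|^2-|p_+|^2\big).\label{O}
\end{gather}
They imply the remaining field equations (see the appendix):
\begin{equation}\label{S}
\theta=rD_L\phi,\qquad LQ=-\sigma qr\Im(\bar\phi\theta),\qquad L(rf)=\gamma rf+2\sigma|\theta|^2/N .
\end{equation}
We will use two consequences:
\begin{gather}
\partial_t(rf)=2\sigma|\theta|^2/N-\tfrac12\sigma Nr^2|p|^2f^2,\label{ft}\\
\partial_t(r|p|^2)+(rc|p|^2)'+\gamma r|p|^2=2r\Re(\bar pS).\label{en}
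\end{gather}
The field $Y=r^{-1}\partial_r$ satisfies $[Y,L]=\gamma Y$. Hence
\begin{equation}\label{com}
\big(D_L+(j+1)\gamma\big)Y^jp=S_j,\qquad S_0=S .
\end{equation}
Each term of $S_j$ is one of $\theta$, $Q\phi$, $m^2\phi$, $Y^ip$, $Y^i\bar p$ (with $i<j$), times a smooth function of $r,\phi,N,Q,f$ and of the $Y^ip$ with $i<j$.

\subsection{The phase space}

\begin{lemma}\label{mass}
Let $f_0>0>f(r_1)$. Then $f$ has exactly one zero $r_+$ in $I_+$. It is simple and $1<r_+<\sqrt3$. If $r_-$ is the largest zero of $f$ in $I_-$, then
\[
h(r)-h(r_+)\le rf\le h(r)\ \text{ on }[r_-,r_+],\qquad\int_{r_-}^{r_+}\Big(\frac{Q^2}{r^2}+m^2r^2|\phi|^2+r^2f|p|^2\Big)dr\le\frac23 .
\]
\end{lemma}
\begin{proof}
By \eqref{R}, the integrand is the derivative of $h-rf$, which is twice the Hawking mass. This function therefore increases from $h(r_-)>0$ as long as $f\ge0$. Since $h(\sqrt3)=0$, $f$ vanishes before $\sqrt3$. For $r>1$ we have $(rNf)'=NK<0$, so the zero is unique and simple. Finally $h(r_+)\le\frac23$.
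\end{proof}

The phase space is the open set
\[
\cD=\big\{x\in X:\ f_0>0,\ f(r_1)<0,\ \Delta(r_1,r_+)>0\big\}.
\]
Thus the data contain a trapped sphere of radius $r_1$, which is not too small. The last condition is the one which will exclude an extremal limit.

Let $\cB\subset\cD$ be the set of black holes, that is, of states with $p=0$ and $\phi_0=0$. It is parametrized by $(M,Q)$ through $Q_0=Q$ and $f_0=\frac23-2M+Q^2$. For $B\in\cB$, \eqref{FQ} and \eqref{Delta} show that the only zeros of $F$ in $[r_1,2]$ are $a$ and $b$, and that they are simple. Every subextremal black hole with $b>1$ belongs to $\cB$ if $r_1<a$ is close to $a$.

For $x\in\cD$ the field $L$ points outwards at both ends of each zone, so no boundary condition is needed. By \eqref{ft}, at fixed $r$ the inequality $f<0$ persists in $I_-$ and $f>0$ persists in $I_+$. Hence $r_+(t)$ is nondecreasing and solutions stay in $\cD$.

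\begin{proposition}\label{local}
Equations \eqref{R}--\eqref{O} define a local semiflow $\Phi_t$ on $\cD$. Each map $\Phi_t$ is continuous and open. A solution can be continued as long as $\|x(t)\|_1$ is bounded, and it defines a smooth solution of the field equations.
\end{proposition}

The proof is in the appendix.

\subsection{Resonances}\label{res}

For $B\in\cB$ we denote by $c_B=-\sigma F/2$, $\gamma_B$ and $\alpha_B$ the corresponding coefficients. The function $c_B$ vanishes only at $a$ and $b$, where $\gamma_B=|F'|/2>0$. So there is $\kappa>0$ such that
\begin{equation}\label{beta}
\gamma_B+\beta c_B^2\ge3\kappa\qquad\text{for all large }\beta .
\end{equation}

\begin{lemma}[Red-shift]\label{red}
Let $c(t,r)$ be real, with $\|c-c_B\|_1$ sufficiently small, and let $\gamma=(rc)'/r$. Along every integral curve of $\partial_t+c\,\partial_r$, the integrals of $\gamma$ and of $\gamma_B$ over $[s,t]$ are at least $\kappa(t-s)-C$.
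\end{lemma}
\begin{proof}
Fix $\beta$ in \eqref{beta}. Both $\gamma+\beta cc_B$ and $\gamma_B+\beta cc_B$ exceed $\kappa$. Moreover $cc_B$ is the derivative along the curve of a primitive of $c_B$, which is bounded.
\end{proof}

\begin{corollary}\label{up}
Consider a global solution with $\phi_0$ bounded and $\|p\|_0+(|Q_0|+m)|\phi_0|\to0$. Suppose that $(Q_0,f_0)$ tends to the parameters of some $B\in\cB$. Then $\|p\|_k\to0$ for all $k$. If $\|p\|_0$ decays exponentially, so does every $\|p\|_k$.
\end{corollary}
\begin{proof}
We have $\|c-c_B\|_1\to0$. Apply Lemma \ref{red} to \eqref{com}, by induction on $j$. The last statement follows by interpolation.
\end{proof}

If the geometry is frozen at $B$, the equations for $y=(p,\phi_0)$ are the linear charged Klein-Gordon equation, which we write $\dot y=\cA_By$. It is of the following general form. On $X_k=C^k(I_-)\oplus C^k(I_+)\oplus\C^d$, let
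\begin{equation}\label{A}
\cA(p,z)=\big((-c_B\partial_r-\gamma_B+iq\alpha_B)p,\,-z\big)+\mathcal C(p,z),
\end{equation}
where $\mathcal C:X_k\to X_{k+1}$ is bounded for every $k\ge0$.

By Lemma \ref{red} and commutation with $Y$, the first term generates an exponentially decaying semigroup on each $X_k$. Since $\mathcal C$ is compact, $e^{t\cA}$ is quasi-compact on $X_0$ \cite[Section V.3]{EN}. Thus the spectrum in the closed right half plane consists of finitely many eigenvalues of finite multiplicity, and $e^{t\cA}$ decays exponentially on the complementary spectral subspace. The eigenvectors are smooth, because the resolvent of the first term preserves each $X_k$.

We call $B$ \emph{unstable} if $\cA_B$ has an eigenvalue with positive real part, and \emph{stable} if it has none in the closed right half plane. Up to a factor $-i$ and a gauge shift, these eigenvalues are the spherically symmetric resonances of \cite{Be,BeHa}.

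We need a perturbation result which allows the characteristics to move. A smooth $y(t)=(p,z)$ is an \emph{$(\eps,\nu)$-solution} for $\cA$ if, for some real $c(t,r)$,
\[
\dot y=\cA y+\big((c_B-c)p',0\big)+R,\qquad\|c-c_B\|_1\le\eps,\qquad\|R\|_1\le\eps\|y\|_1+\nu .
\]

\begin{lemma}\label{pert}
For $\cA$ as in \eqref{A} there is $\eps>0$ with the following properties.
\begin{itemize}
\item[(i)] If $\cA$ has no eigenvalue in the closed right half plane, every $(\eps,\nu)$-solution satisfies $\|y(t)\|_1\le Ce^{-\kappa t}\|y(0)\|_1+C\nu$.
\item[(ii)] Suppose that $\cA$ has an eigenvalue with positive real part, and fix an eigenvector $y_*$ (on which $\eps$ may depend). For a global $(\eps,0)$-solution starting from a nonzero multiple of $y_*$, $\|y(t)\|_0$ grows exponentially along a sequence of times.
\end{itemize}
\end{lemma}
\begin{proof}
The functions $p$ and $Yp$ solve transport equations along $\partial_t+c\,\partial_r$. The damping coefficients are $\gamma_B$ and $\gamma_B+\gamma$, and the sources are bounded by $C(\|y\|_0+\|R\|_1)$. Gronwall's lemma gives $\|y(t)\|_1\le C_T(\|y(0)\|_1+\nu)$ on $[0,T]$. Duhamel's formula then gives
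\begin{equation}\label{weak}
\|y(t)-e^{t\cA}y(0)\|_0\le C_T\big(\eps\|y(0)\|_1+\nu\big),\qquad0\le t\le T .
\end{equation}
Insert this in the transport equations and use Lemma \ref{red}. For $T$ large, and $\eps$ small depending on $T$, we obtain
\begin{equation}\label{strong}
\|y(T)\|_1\le\tfrac14\|y(0)\|_1+C_T\big(\|y(0)\|_0+\nu\big),
\end{equation}
with $C_T$ independent of $\eps$.

(i) Choose $T$ so that $e^{T\cA}$ has norm at most $\frac14$ on $X_0$, and set $\|y\|_*=\|y\|_0+\|y\|_1/(4C_T)$. For small $\eps$, \eqref{weak} and \eqref{strong} give $\|y(T)\|_*\le\frac12\|y(0)\|_*+C\nu$. Iterate.

(ii) Let $\Pi$ be the spectral projection for the open right half plane. On $\ker\Pi$ the semigroup grows at most polynomially. So there are a large $T$ and $k_1\ge1$ such that $e^{T\cA}$ has norm at most $k_1$ on $\ker\Pi$ and expands by at least $k_1+2$ on $\operatorname{Ran}\Pi$. Choose $k_2\ge2C_T$ so large that $y_*$ lies in the cone
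\[
\|(1-\Pi)y\|_0\le\|\Pi y\|_0,\qquad\|y\|_1\le k_2\|\Pi y\|_0 .
\]
If $y(0)$ is in this cone and $\eps$ is small, then
\[
\|\Pi y(T)\|_0\ge(k_1+1)\|\Pi y(0)\|_0\ge\|(1-\Pi)y(T)\|_0,\qquad\|y(T)\|_1\le2k_2\|\Pi y(0)\|_0 .
\]
So $y(T)$ is in the cone and $\|\Pi y\|_0$ has at least doubled. Iterate.
\end{proof}

If $B'$ is close to $B$, solutions of $\dot y=\cA_{B'}y$ are $(\eps,0)$-solutions for $\cA_B$. Hence \emph{the unstable black holes form an open set}. By complex conjugation this set is invariant under $Q\mapsto-Q$.

\section{The end state of the instability}\label{s3}

\begin{theorem}[Final state]\label{thmA}
Let $q\in\R$ and $m>0$. For every $x\in\cD$ the solution is global, and $\Phi_t(x)$ converges in $X$ to a black hole $B_\infty\in\cB$. Its radii satisfy $b_\infty\ge r_+(0)$, and $a_\infty\ge r$ for every $r\in I_-$ with $f(0,r)<0$. If $B_\infty$ is stable, the convergence is exponential.
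\end{theorem}

\begin{theorem}[End state of the instability]\label{thmB}
Let $q\in\R$ and $m>0$.
\begin{itemize}
\item[(i)] For generic $x\in\cD$, the black hole $B_\infty$ is not unstable.
\item[(ii)] Let $B\in\cB$ be unstable. There are $\delta,\eta>0$ such that, for generic $x$ with $\|x-B\|_0<\delta$,
\[
|Q_\infty|\le|Q|-\eta,\qquad M_\infty\le M-\eta,\qquad a_\infty^2+b_\infty^2\ge a^2+b^2+\eta .
\]
\item[(iii)] Let $B\in\cB$ be stable. If $\|x-B\|_1$ is small, then $\|\Phi_t(x)-B\|_1\le C\|x-B\|_1$ for all $t\ge0$, and $\Phi_t(x)$ converges exponentially.
\end{itemize}
\end{theorem}

We now take $m=\mu|q|$ with $\mu\ge0$ fixed and $q$ small. For $B\in\cB$ set
\[
\omega=\frac{a+b}{a^2+b^2},\qquad J=\frac{ab(b-a)}{a^2+b^2},\qquad G=\frac1{a^2+b^2}\int_a^b\Big(Q^2\frac{(\omega r^2-r)^2-J^2}{r^2F}-\mu^2r^2\Big)dr .
\]
The function $\omega r^2-r$ equals $-J$ at $a$ and $J$ at $b$, so the integrand is smooth. The number $q^2G$ is the leading order of the linear growth rate found in \cite{DRS,BeHa}.

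Fix $B_i=(M_i,Q_i)\in\cB$ with $Q_i>0$ and $G(B_i)>0$. Define $\bar M$ and $\bar\rho$ by
\begin{equation}\label{law}
\frac{d\bar M}{dQ}=\omega Q,\qquad\bar M(Q_i)=M_i,\qquad\qquad\bar\rho(Q)=\int_Q^{Q_i}\frac{2G}J\big(\bar M(s),s\big)\,\frac{ds}s .
\end{equation}
Along this curve $F'(a)\,da=-2JQa^{-3}dQ$ and $F'(b)\,db=2JQb^{-3}dQ$, so both radii grow as $Q$ decreases. Since $F(1)\ge h(1)-h(b)$, the curve stays in a compact subset of $\cB$ for $0\le Q\le Q_i$.

\begin{theorem}[The final black hole at weak coupling]\label{thmC}
Assume one of the following.
\begin{itemize}
\item[(a)] $\bar\rho$ vanishes in $(0,Q_i)$, and its largest zero $Q_f$ there is simple.
\item[(b)] $\mu=0$ and $\bar\rho>0$ on $[0,Q_i)$. We then set $Q_f=0$.
\end{itemize}
For every $\eta>0$ there are $q_0,\delta>0$ such that the following holds for $0<|q|<q_0$. The black hole $B_i$ is unstable. For generic $x$ with $\|x-B_i\|_1<\delta$, the solution is global and converges exponentially in $X$ to a state with $p=0$, whose parameters satisfy
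\[
|M_\infty-\bar M(Q_f)|+|Q_\infty-Q_f|<\eta .
\]
In case (a), $\phi\to0$ and $G(B_\infty)<0$. In case (b), $Q_\infty=0$ and $\phi$ tends to a constant $\phi_\infty$ with $\big||\phi_\infty|^2-\bar\rho(0)\big|<\eta$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Part (iii) of Theorem \ref{thmB} applies to the black holes of \cite{Be}, and part (ii) to those of \cite{BeHa} when $m>0$. In part (i) we do not exclude a limit with a real resonance.
\item In case (a) the discharge does not stop where $G$ changes sign. It goes on until the integral in \eqref{law} returns to zero. Neither $Q_f$ nor $\bar M(Q_f)$ depends on $q$ or on the perturbation.
\item Case (a) holds for almost every $\mu>0$ with $G(B_i)>0$. Indeed $\bar\rho=\rho_0-\mu^2\rho_1$, where $\rho_0$ is bounded and $\rho_1$ is comparable to $\log(Q_i/Q)$. So a zero exists, and it is simple unless $\mu^2$ is a critical value of $\rho_0/\rho_1$.
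\item For $\mu=0$ and $Q\neq0$, one has $G>0$ when $b\ge6a$, by the sign computation in \cite[Section 4]{BeHa}. If $M_i\le1/12$, then $a\le3M\le\frac14$ and $h(b)\le2M\le\frac16$ along the whole curve, so $b\ge6a$ there. Hence (b) holds: \emph{a weakly coupled massless field turns every charged black hole with $M\le1/12$ into a De Sitter-Schwarzschild black hole}. For small $\mu>0$ we get $Q_f\le Q_ie^{-\kappa/\mu^2}$.
\end{enumerate}
\end{remark}

\section{Estimates for large data}\label{s4}

In Sections \ref{s4} and \ref{s5} we assume $m>0$ and fix a solution. Constants depend on its initial state but not on time.

Since $h(r_+(t))\le h(r_+(0))<h(1)$, Lemma \ref{mass} provides a fixed closed neighbourhood $U$ of $r=1$ on which $\kappa\le f\le C$. The same lemma bounds the $L^2(U)$ norms of $p$, $\phi$ and $Q$. By \eqref{R},
\begin{equation}\label{U}
\|p\|_{L^2(U)}+\sup_U\big(|\phi|+|Q|+N+N^{-1}\big)\le C .
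\end{equation}

\subsection{Estimates in the outer zone}

\begin{proposition}\label{outer}
For every $k$, $\|p(t)\|_{C^k(I_+)}$ is bounded uniformly in $t$, and so is $\int_t^{t+1}|p_-|^2$. Along characteristics in $I_+$ we have $\int_s^t\gamma\ge\kappa(t-s)-C$.
\end{proposition}
\begin{proof}
All radial integrals are over $I_+$ unless indicated. Set
\[
W=1+Q^2+|\phi|^2,\qquad\Sigma(r)=\int_1^rNW,\qquad\ell=\log N(t,2)=\int r|p|^2 .
\]
We have $0\le-K\le CW$, and $-K\ge\kappa W$ outside $U$. Since $rc=-\frac12f_0+\frac12\int_1^rN|K|$, it follows from \eqref{R} and \eqref{U} that
\[
\kappa\Sigma-C\le rc\le C\Sigma,\qquad|S|\le C\Big(|p_-|+NW+\Sigma+\int_1^r(1+\Sigma)|p|\Big).
\]
Let $w=e^{-\beta(r-1)}$ and
\[
E=\int wr|p|^2,\qquad H_0=\int wNW,\qquad H_1=\int wNW|p|^2,\qquad H_2=\int w\Sigma|p|^2 .
\]
Until $\beta$ is fixed, constants do not depend on it. Multiply \eqref{en} by $w$ and integrate. The flux at $r=2$ has a good sign, so
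\[
\dot E+\tfrac12f_0|p_+|^2+\kappa H_1+\beta\kappa H_2\le C+C\beta\ell+C\int w|p||S| .
\]
As $w$ decreases and $\Sigma$ increases, we have $\int w\Sigma\le H_0$ and
\[
\int w(r)|p(r)|\int_1^r(1+\Sigma)|p|\,ds\,dr\le\Big(\int\sqrt{w(1+\Sigma)}\,|p|\Big)^2\le\ell+H_2 .
\]
Therefore $\int w|p||S|\le C\big(|p_-|\sqrt\ell+\sqrt{H_0H_1}+H_0+H_2+\ell\big)$.

Next, $|(NW)'|\le CNW(1+|p|^2)$ by \eqref{R}. An integration by parts gives $\beta H_0\le C(1+H_0+H_1)$. For large $\beta$ the terms $\sqrt{H_0H_1}$, $H_0$ and $H_2$ are thus absorbed on the left, up to a constant. Fix such a $\beta$. Then $H_1\ge\kappa\int N'=\kappa(e^\ell-1)$. By \eqref{O}, $\frac12f_0|p_+|^2=\frac12f_0|p_-|^2-\frac d{dt}\log f_0$. We obtain
\[
\frac d{dt}(E-\log f_0)+\tfrac12f_0|p_-|^2+\kappa e^\ell\le C\big(1+\ell+|p_-|\sqrt\ell\big).
\]
Since $E\le\ell$ and $\kappa\le f_0\le C$, this gives $\frac d{dt}(E-\log f_0)+\kappa|p_-|^2\le C-E$. So $E$ and $\int_t^{t+1}|p_-|^2$ are bounded. Consequently $\phi,N,Q,\alpha,f$ are bounded on $I_+$, and $|\theta|\le C(1+|p_-|)$.

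We have $\gamma\ge0$ on $I_+$ and $\gamma\ge\kappa$ outside $U$. On $U\cap I_+$ we have $c\le-\kappa$, so a characteristic spends a bounded time there. This proves the last claim. If $p,\dots,Y^{j-1}p$ are bounded, then $|S_j|\le C(1+|p_-|)$, and integrating \eqref{com} bounds $Y^jp$.
\end{proof}

\subsection{Estimates in the inner zone}

On $I_-$ we have $N\le1$. Set $V(r)=\int_r^1|p|$. Cauchy-Schwarz and \eqref{R} give
\begin{equation}\label{V}
V^2\le C|\log N|,\qquad|\phi-\phi_0|\le V,\qquad|Q-Q_0|\le C(|\phi_0|+V)V .
\end{equation}
Hence $N$ times any polynomial in $|\phi|$ and $|Q|$ is bounded. In particular $c$, $\gamma$ and $(rNf)'$ are bounded, and
\begin{equation}\label{Sin}
|S|\le C\big(|\phi_0|+|p_+|+V\big)\qquad\text{on }I_- .
\end{equation}
By \eqref{E} and Gronwall's lemma, $\|p\|_0$ is bounded on bounded time intervals. By \eqref{com} the same holds for $\|p\|_1$. \emph{The solution is therefore global.}

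\begin{lemma}[The horizons]\label{hor}
There are nondecreasing characteristics $r=a(t)\in I_-$ and $r=b(t)\in I_+$, defined for all $t\ge0$, such that $f\ge0$ on $[a(t),1]$, $b(t)\ge r_+(t)$, and
\[
\int_0^\infty\Big(\frac{|\theta|^2}N(t,a(t))+|\theta|^2(t,b(t))\Big)dt<\infty .
\]
\end{lemma}
\begin{proof}
By \eqref{S}, $f\le0$ propagates forwards along characteristics in $I_-$, and $f\ge0$ does so in $I_+$. In each zone, the initial points of the characteristics which leave through a given end form a relatively open interval. Let $a(0)$ be the infimum of those which reach $\Gamma$ from $I_-$, and $b(0)$ the infimum of those which reach $r=2$. The characteristics from these two points never leave.

A point with $a(t)<r\le1$ lies on a characteristic which reaches $\Gamma$, so $f>0$ there. Likewise $f<0$ for $r>b(t)$. Hence $\dot a,\dot b\ge0$ and $b(t)\ge r_+(t)$.

Along $r=a(t)$ we have $L(h-rf)=\dot a\,(1-r^2-K)+2|\theta|^2/N\ge2|\theta|^2/N$ and $h-rf\le\frac23$. Along $r=b(t)$ we have $2|\theta|^2/N=L(rf)-K\dot b$, where $f,K,N$ are bounded. Integrate both relations.
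\end{proof}

We denote the limits of $a(t)$ and $b(t)$ by $a_\infty$ and $b_\infty$.

\section{Proof of Theorem \ref{thmA}}\label{s5}

We write $Z=(\phi,N,Q,\alpha,rNf,\theta)$. The radial equations have the form $Z'=\mathcal R(r,Z,p)$, with $\mathcal R$ polynomial in $Z$ and at most quadratic in $p$. The coefficients $c$, $\gamma$ and $S$ are smooth functions of $(r,Z)$.

\subsection{Limits in the outer zone are static}\label{ss51}

Let $t_n\to\infty$. On $I_+$ we have $\theta(t,r)=\theta(t,b(t))+\int_{b(t)}^r\theta'$. The first term is in $L^2(0,\infty)$ and the second is bounded. So $p_-=-2\theta(1^+)/f_0$ is the sum of a bounded function and an $L^2$ function. By \eqref{O}, \eqref{com} and Proposition \ref{outer}, the functions $\phi_0,Q_0,f_0$ and the $Y^jp|_{I_+}$ are uniformly continuous in time.

We pass to a subsequence along which their translates by $t_n$ converge locally uniformly. Then the translates of $\theta|_{I_+}$ and of $p_-$ converge in $L^2_{\rm loc}(dt)$. The limit solves \eqref{R}, \eqref{E} and \eqref{S} on $\R\times I_+$. It is bounded with all its radial derivatives, it inherits the lower bound on $\int\gamma$, and $c=\theta=0$ on $r=b_\infty$.

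For this limit, reparametrize time and change the gauge so that $N=1$ and $\alpha=0$ on $r=b_\infty$. The equations keep their form. By \eqref{S}, $\phi$ and $Q$ are now constant on $r=b_\infty$. So all of $Z$ is constant there.

We claim that the value of $Z$ on $r=b_\infty$ determines the solution, among those with $Z,p,p'$ bounded on $\R\times I_+$. Denote by $\delta$ the difference with a second such solution, and set
\[
u(s)=\sup\big\{|\delta p(t,r)|:\ t\in\R,\ |r-b_\infty|\le s\big\}.
\]
The radial equations give $|\delta Z|\le C\int_0^su$ for $|r-b_\infty|\le s$. Equation \eqref{E} gives $|(D_L+\gamma)\delta p|\le C|\delta Z|$, with the coefficients of the first solution. Since $rc$ is nondecreasing and vanishes at $b_\infty$, backward characteristics move towards $b_\infty$. Integrating along them from $t=-\infty$ gives $u(s)\le C\int_0^su$. Hence $u=0$, which proves the claim.

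Comparison with its time translates shows that the limit is static. If $\phi(b_\infty)=0$, comparison with the exact solution having the same $Q$ and $b_\infty$ shows that $\phi\equiv0$ on $I_+$. Since the limit is static, the reparametrization was linear and the gauge change added a constant to $\alpha$. We return to the time $t$ and keep the gauge $\alpha(b_\infty)=0$. The translated solutions are put in the same gauge by the same constant shift of $\alpha$.

\subsection{Propagation into the inner zone and absence of hair}\label{ss52}

Where $f>0$, the change of time $d\tau=dt+\sigma\,dr/(Nf)$ diagonalizes the static metric. A radial gauge transformation gives $A=\alpha\,d\tau$ and a field $\varphi(r)$ with $|\varphi|=|\phi|$. With $\psi=r^2Nf\varphi'$, the static equations are those for $N,\alpha,rNf$ in \eqref{R}, together with
\begin{gather*}
\psi'=r^2\Big(m^2N-\frac{q^2\alpha^2}{Nf}\Big)\varphi,\qquad Q'=-\frac{q^2r^2\alpha|\varphi|^2}{Nf},\qquad q\,\Im(\bar\varphi\psi)=0,\\
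H:=r^4N^2f^2|p|^2=|\psi|^2+q^2r^4\alpha^2|\varphi|^2 .
\end{gather*}
This system is regular while $r,N,f>0$. Continue the static solution inwards to the maximal interval $(a_*,b_\infty)$ on which this holds, and denote it by $(Z^*,p^*)$.

\begin{lemma}\label{side}
Let $s>a_*$ and $s\ge r_1$. Then $p(t_n+t,\cdot)\to p^*$ in $L^2(s,1)$ and $Z(t_n+t,\cdot)\to Z^*$ uniformly on $[s,1]$, locally uniformly in $t$.
\end{lemma}
\begin{proof}
Translate time by $t_n$, fix $T$, and let $\delta$ denote the difference with the static solution. By Section \ref{ss51}, $\eps_n=\sup_{|t|\le T}|\delta Z(t,1^-)|$ and $\int_{-T}^T|\delta p_-|^2$ tend to zero.

Follow the characteristic backwards from $(T,1)$ until it reaches $r=s$, and continue along $r=s$. Call this curve $r=\xi(t)$, and set $E(t)=\int_\xi^1|\delta p|^2$. While $E$ and $\eps_n$ are small, the radial equations give $|\delta Z|\le C(\eps_n+\sqrt E)$ on $[\xi,1]$. There we then have $c\ge\kappa$, $|c'|\le C$ and, since $p^*$ is smooth, $|D_L\delta p|\le C(|\delta p|+|\delta Z|)$. As $c-\dot\xi\ge0$ at $r=\xi$, we get
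\[
-\dot E\le C\big(E+\eps_n^2+|\delta p_-|^2\big),\qquad E(T)=0 .
\]
Gronwall's lemma and a continuity argument give $E\to0$ uniformly on $[-T,T]$. Finally $\xi=s$ for $t\le T-1/\kappa$, and $T$ is arbitrary.
\end{proof}

Trapped spheres stay trapped, so Lemma \ref{side} shows that $a_*\ge r$ for every $r\in I_-$ with $f(0,r)<0$. In particular $a_*>r_1$. Lemma \ref{mass} passes to the limit, and the static solution satisfies
\begin{equation}\label{fin}
\int_{a_*}^1r^2f|p|^2\,dr\le\tfrac23 .
\end{equation}

\begin{lemma}\label{hair}
The static solution has $\varphi\equiv0$.
\end{lemma}
\begin{proof}
By \eqref{V}, $NK$ and $NQ$ are bounded on $(a_*,1]$. So $rNf$ has a limit at $a_*$. If this limit were positive, \eqref{fin} would give $p\in L^2(a_*,1)$. All unknowns would then have finite limits with $N,f>0$, contradicting maximality. Hence $N^2f\le Nf\le C(r-a_*)$. Since $r^2f|p|^2=H/(r^2N^2f)$, \eqref{fin} implies $\liminf_{r\to a_*}H=0$.

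We have $(\alpha Q)'\le0$ and $\alpha(b_\infty)=0$, so $\alpha Q\ge0$. Therefore $|\alpha|$ is nonincreasing in $r$. A computation gives
\[
H'=2m^2r^2N\,\Re(\bar\varphi\psi)+q^2(r^4\alpha^2)'|\varphi|^2 .
\]
If $q\alpha\not\equiv0$, then near $a_*$ we have $\kappa\le|\alpha|\le C$ and $|\alpha'|\le C$, so $|H'|\le CH$. It follows that $H=0$ near $a_*$, and so $\varphi\equiv0$.

If $q\alpha\equiv0$, then $\Re(\bar\varphi\psi)$ is nondecreasing and tends to $0$ at $b_\infty$. So it is nonpositive, and $H$ is nonincreasing. Thus $H\equiv0$ and $\psi\equiv0$. Since $m>0$, $\varphi\equiv0$.
\end{proof}

Every subsequential limit is therefore a black hole, with a charge $Q_*$, a metric function $F$ and radii $a_*>r_1$, $b_\infty\ge r_+(0)$. It belongs to $\cB$. By \eqref{Delta}, $F'(a_*)\ge2\kappa_0$ with $\kappa_0>0$ independent of the subsequence. We also conclude that $\phi_0\to0$ and that $p\to0$ in $C^\infty(I_+)$ as $t\to\infty$.

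\subsection{The red-shift at the event horizon}

So far the energy could still concentrate between the event horizon and the sphere $r=a_*$. Set
\[
\ell(t)=\int_{a(t)}^1r|p|^2\,dr=-\log N(t,a(t)).
\]

\begin{proposition}\label{nonlin}
There is $k\in L^1(0,\infty)$, $k\ge0$, such that
\[
\dot\ell\le-\kappa_0(1-e^{-\ell})+k(t)(1+\ell)+o(1)\qquad(t\to\infty).
\]
Consequently $\ell\to0$.
\end{proposition}
\begin{proof}
We take $k=C\big(\dot a+|\theta|^2N^{-1}(t,a(t))\big)$. It suffices to prove the inequality along a sequence $t_n$ as in Sections \ref{ss51} and \ref{ss52}. We work at time $t_n$ on $[a,1]$, where $a=a(t_n)$. Let $K_*=1-r^2-Q_*^2/r^2$, so that $K_*(a_*)=a_*F'(a_*)>0$.

\emph{Step 1.} Fix $\ell_0>0$, and let $s_n$ be the smallest point of $[a,1]$ where $N\ge e^{-\ell_0}$. We claim that $\liminf s_n\ge a_*$. Otherwise $s_n\le a_*-\eta$ along a subsequence, for an $\eta>0$ which we may take as small as we wish. Lemma \ref{side} and Cauchy-Schwarz give
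\[
V(a_*-\eta)\le V(a_*+\eta)+C\sqrt{\ell_0\eta}=o(1)+C\sqrt{\ell_0\eta}.
\]
By \eqref{V}, $K\ge\frac12K_*(a_*)$ on $[a_*-\eta,a_*]$ for small $\eta$ and large $n$. The functions $rNf$ are uniformly Lipschitz and converge to $rF$ on $(a_*,1]$, so their value at $a_*$ tends to $0$. Integrating $(rNf)'=NK$ gives $f(a_*-\eta)<0$. This contradicts $f\ge0$ on $[a,1]$.

The claim and the same bound on $V$ give $V(s_n)\to0$. On $[a,s_n)$ we have $N\le e^{-\ell_0}$ and $V^2\le C|\log N|$. Since $\ell_0$ is arbitrary, $N^\eps V\to0$ uniformly on $[a,1]$ for every $\eps>0$. By \eqref{V},
\begin{equation}\label{small}
\sup_{[a,1]}N^{1/2}\Big(V+|K-K_*|+(1+V)(1+|Q|)|\phi|\Big)\to0 .
\end{equation}

\emph{Step 2.} The measure $dN=Nr|p|^2dr$ on $[a,1]$ has mass $1-e^{-\ell}$. By Step 1 and Lemma \ref{side}, its mass outside any neighbourhood of $a_*$ tends to zero. Also $\int N^{-1/2}dN\le2$. Using \eqref{small} we get
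\[
\int_a^1\gamma r|p|^2\,dr=\int_a^1\frac K{2r}\,dN=\tfrac12F'(a_*)(1-e^{-\ell})+o(1).
\]

\emph{Step 3.} We have $\int_a^1N^{1/2}|p|\le C$. So \eqref{small} shows that the terms of $S$ containing $\phi$ contribute $o(1)$ to $\int_a^1r|p||S|$. Since $K\le1$ and $N$ is nondecreasing,
\[
0\le rc=a\dot a+\frac12\int_a^rNK\le\dot a+N(r).
\]
Hence $|\theta'|\le C(\dot a+N)|p|+CN(1+|Q|)|\phi|$. With \eqref{small} again,
\[
\int_a^1|p||\theta|\le V(a)|\theta(a)|+\int_a^1V|\theta'|\le\frac{|\theta(a)|^2}{N(a)}+C\dot a\,V(a)^2+o(1).
\]
Finally $V(a)^2\le C\ell$. Integrating \eqref{en} over $[a(t),1]$ and dropping the flux at $\Gamma$ gives the inequality.

For the last statement, let $\tilde\ell=(1+\ell)\exp\big(\int_t^\infty k\big)-1\ge\ell$, and fix $\eps>0$. At large times, $\tilde\ell\ge\eps$ implies $\ell\ge\eps/2$. The derivative of $\tilde\ell$ is then bounded above by a negative constant. So $\limsup\tilde\ell\le\eps$.
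\end{proof}

Along any of our subsequences, $\dot a(t_n+t)=c(t_n+t,a(t_n+t))$ now tends to $F(a_\infty)/2$, locally uniformly in $t$. This limit must vanish, so $a_*=a_\infty$. By \eqref{FQ}, $Q_*^2=\mathcal Q(a_\infty,b_\infty)$ does not depend on the subsequence. As $Q_0$ is continuous, $(Q_0,f_0)$ converges to the parameters of a single black hole $B=B_\infty$.

\subsection{End of the proof}

It remains to cross the event horizon. Choose a large $T$ and a point $\xi(T)<a(T)$. Let $\xi(t)$ follow the characteristic from this point until it reaches $r_1$, and stay at $r_1$ afterwards. Set
\[
w=\exp\Big(-\beta\int_{a_\infty}^rc_B\Big),\qquad E(t)=\int_\xi^1wr|p|^2 .
\]
By \eqref{Sin} and Proposition \ref{nonlin}, $|S(r)|\le o(1)+C\int_r^{\max(r,a_\infty)}|p|$. The kernel $\sqrt{w(r)/w(s)}$, on $r_1<r<s<a_\infty$, tends to zero in $L^2$ as $\beta\to\infty$. So we can fix $\beta$ such that \eqref{beta} holds and
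\[
2\int_\xi^1wr|p||S|\le\kappa E+o(1)\sqrt E .
\]
On $[\xi,1]$, \eqref{R} gives $\|c-c_B\|_{C^1}\le C\sqrt E+o(1)$ while $E\le1$. Hence there is $\eps>0$ such that $\gamma+\beta cc_B\ge2\kappa$ on $[\xi,1]$ when $E\le\eps$ and $t$ is large. In that case \eqref{en} yields $\dot E\le-\kappa E+o(1)$. Since $\ell\to0$, we can choose $T$ large and then $\xi(T)$ close to $a(T)$ so that $E(T)<\eps$. Then $E\le\eps$ for all $t\ge T$, and $E\to0$.

The function $c_B$ is negative on $[r_1,a_\infty)$ and has a simple zero at $a_\infty$. As long as $\xi>r_1$, we therefore have at large times
\[
\frac d{dt}(a-\xi)=\int_\xi^ac'\,dr\ge\kappa(a-\xi).
\]
So $\xi$ reaches $r_1$ in finite time, and $\|p\|_{L^2(I_-)}\to0$. Now $S\to0$ uniformly by \eqref{Sin}, and Lemma \ref{red} gives $\|p\|_0\to0$. Corollary \ref{up} gives convergence in $X$.

Finally, $y=(p,\phi_0)$ is an $(\eps,0)$-solution for $\cA_B$ as long as $\|x(t)-B\|_1$ is small. If $B$ is stable, Lemma \ref{pert}(i) shows that $\|y\|_1$ decays exponentially. We conclude with $|\dot Q_0|+|\dot f_0|\le C\|y\|_1^2$ and Corollary \ref{up}. \qed

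\section{Proof of Theorem \ref{thmB}}\label{s6}

Part (iii) follows from the last paragraph of Section \ref{s5} and a continuity argument. Part (i) follows from Theorem \ref{thmA} and the next result, which also allows $m=0$.

\begin{proposition}\label{meagre}
Let $q\in\R$ and $m\ge0$. The states whose solution is global and converges in $X$ to an unstable black hole form a meagre subset of $\cD$.
\end{proposition}
\begin{proof}
Write the system as $\dot x=(-c[x]p',0)+\mathcal G[x]$. By \eqref{R}, the maps $c$ and $\mathcal G$ are smooth for the norm $\|\cdot\|_1$ on the source and on the target. Let $B$ be unstable. The linearization at $B$ is $\cA=\cA_B\oplus0$, where $0$ acts on $(Q_0,f_0)$. It has the form \eqref{A}. Let $y_*\in X$ be an eigenvector for an eigenvalue with positive real part.

Let $x(t)$ and $\tilde x(t)$ be two solutions which stay in $\mathcal V_B=\{\|x-B\|_2\le\delta_B\}$. Their difference $y=\tilde x-x$ is an $(\eps,0)$-solution for $\cA$, with speed $c[\tilde x]$ and remainder
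\[
R=\big((c[x]-c[\tilde x])p',0\big)+\mathcal G[\tilde x]-\mathcal G[x]-d\mathcal G[B]\,y,\qquad\|R\|_1\le C\delta_B\|y\|_1 .
\]
Fix $\delta_B$ so small that $\mathcal V_B\subset\cD$ and Lemma \ref{pert}(ii) applies. Let $\mathcal S_B$ be the set of states whose solution stays in $\mathcal V_B$ for all $t\ge0$. It is closed by Proposition \ref{local}. By Lemma \ref{pert}(ii), it meets each line parallel to $y_*$ in at most one point. So it is nowhere dense. Since $\Phi_n$ is continuous and open, $\Phi_n^{-1}(\mathcal S_B)$ is nowhere dense too.

The interiors of countably many sets $\mathcal V_{B_j}$ cover the unstable black holes. The states in the proposition lie in $\bigcup_{j,n}\Phi_n^{-1}(\mathcal S_{B_j})$.
\end{proof}

We prove (ii). By Section \ref{res}, there is $d>0$ such that every black hole whose radii differ from $a$ and $b$ by less than $d$ is unstable. Let $0<\eps<d$. For small $\delta$, Theorem \ref{thmA} gives $a_\infty\ge a-\eps$ and $b_\infty\ge b-\eps$. By (i), for generic $x$ one of $a_\infty-a$, $b_\infty-b$ is at least $d$. By \eqref{Delta}, the partial derivatives of $Q^2$ and $M$ with respect to the radii lie between $-C$ and $-\kappa$ on the region involved. So $Q^2$ and $M$ decrease, and $a^2+b^2$ increases, by at least $\kappa d-C\eps$. Take $\eps$ small. \qed

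\section{Proof of Theorem \ref{thmC}}\label{s7}

We may assume $q>0$. Constants are now independent of $q$ and $\delta$. Let $\mathcal N\subset\cB$ be a compact neighbourhood of the arc $\{(\bar M(Q),Q):Q_f\le Q\le Q_i\}$, chosen so that $Q\ge\kappa$ on $\mathcal N$ in case (a). Let $B(t)$ be the black hole with parameters $(Q_0,f_0)(t)$. In this section $M,a,b,\omega,J,G$ refer to $B(t)$. Set
\[
\lambda=qQ_0\phi_0 .
\]
We work on the maximal time interval on which
\begin{equation}\label{boot}
B(t)\in\mathcal N,\qquad|\phi_0|^2\le1+\max_{[Q_f,Q_i]}\bar\rho,\qquad\|p\|_1\le\eps_0 ,
\end{equation}
where $\eps_0$ is small and fixed. There \eqref{R} and \eqref{O} give
\begin{equation}\label{coef}
\begin{gathered}
|\dot\phi_0|\le C\|p\|_0,\qquad|\dot\lambda|+\|qQ\phi-\lambda\|_1\le Cq\|p\|_0,\qquad\|m^2\phi\|_1\le Cq\big(|\lambda|+\|p\|_0\big),\\
|\dot B|+\|N-1\|_1+\|c-c_{B(t)}\|_2\le C\big(q^2+\|p\|_0^2\big).
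\end{gathered}
\end{equation}

\subsection{The neutral operator}

For $q=m=0$, the linear equation for $p$ does not involve $\phi_0$. Write it $\dot p=\cA^0_Bp$. This operator has the form \eqref{A} with $d=0$.

\begin{lemma}\label{neutral}
$\cA^0_B$ has no eigenvalue $\zeta$ with $\Re\zeta\ge0$.
\end{lemma}
\begin{proof}
For an eigenvector set $u=rc_Bp$. Then $\theta'=-u/r$ and $u'=-\theta/r-\zeta rp$. The function $\sigma(|\theta|^2-|u|^2)$ is continuous at $r=1$, and its derivative is $-(\Re\zeta)r^2F|p|^2$. Integration over $[a,b]$ gives $\theta(a)=\theta(b)=0$.

Backward characteristics in $I_-$ move towards $a$. By Lemma \ref{red}, the supremum of $|p|$ over $|r-a|\le s$ is therefore at most $C$ times that of $|\theta|$. Since $\theta=-\int_a^rc_Bp$, Gronwall's lemma gives $p=0$ on $I_-$. The same argument applies on $I_+$.
\end{proof}

So Lemma \ref{pert}(i) applies to $\cA^0_B$. For $B'$ close to $B$, an $(\eps/2,\nu)$-solution for $\cA^0_{B'}$ is an $(\eps,\nu)$-solution for $\cA^0_B$. By compactness, the constants of the lemma are uniform on $\mathcal N$.

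\subsection{A dichotomy}

Fix $T$ large, and then take $\eps_0$ and $q$ small. By \eqref{coef}, on $[t,t+T]$ the function $p$ is an $(\eps,\nu)$-solution for $\cA^0_{B(t)}$ with $\nu=C\sup|\lambda|$. Using $|\dot\lambda|\le Cq\|p\|_0$ we obtain
\[
\sup_{[t,t+T]}\|p\|_1\le C_1\big(\|p(t)\|_1+|\lambda(t)|\big),\qquad\|p(t+T)\|_1\le\tfrac14\|p(t)\|_1+C_1|\lambda(t)| .
\]
Consider the condition $\|p\|_1<4C_1|\lambda|$ at the times $nT$. If it fails, then $\|p\|_1$ is at least halved at the next step. If it holds, then $\lambda$ changes by a factor $1+O(q)$, and the condition holds at the next step.

As long as the condition fails, $p$ decays geometrically from size $\delta$, so $\phi_0$ and $B(t)$ move by $O(\delta)$. There are two possibilities.
\begin{itemize}
\item[(I)] The condition never holds. Then $\lambda\to0$, and by Corollary \ref{up} the solution converges to a black hole at distance $O(\delta)$ from $B_i$.
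\item[(II)] It first holds at a time $t_0$, at which $\|x(t_0)-B_i\|_1\le C\delta$. For $t\ge t_0$ we have $\lambda\ne0$, $\|p\|_1\le C|\lambda|\le Cq$ and $|\dot\lambda|\le Cq|\lambda|$.
\end{itemize}

\subsection{The slow equations}

Assume (II) and $t\ge t_0$. For $B\in\cB$ define
\[
P_B=\frac i{r^2F}\big(\sigma(\omega r^2-r)-J\big),\qquad\Theta_B=\frac i{2r}\big(\omega r^2-r+\sigma J\big).
\]
These functions are smooth on each zone. One checks that
\[
\Theta_B'=-c_BP_B+\frac i{2r},\qquad\Theta_B(1^\pm)=\mp\tfrac12F(1)P_B(1^\mp),\qquad c_BP_B'+\gamma_BP_B=-\frac{\Theta_B}{r^2}-\frac i{2r^2}.
\]
By \eqref{coef}, $p/\lambda-P_{B(t)}$ is therefore an $(\eps,Cq)$-solution for the neutral operator on each interval of length $T$. It is bounded at $t_0$. Iterating Lemma \ref{pert}(i), we get uniformly in $r$
\begin{equation}\label{prof}
p=\lambda\big(P_{B(t)}+O(\cE)\big),\qquad\theta=\lambda\big(\Theta_{B(t)}+O(\cE)\big),\qquad\cE:=q+e^{-\kappa(t-t_0)} .
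\end{equation}
This determines $\dot Q_0$ and $\dot f_0$ to leading order. The growth of $|\phi_0|$ appears only at the next order, and we obtain it from an exact identity. By \eqref{R}, \eqref{E} and $\theta=rD_L\phi$, the function $n=\sigma r^2\Re(\bar\phi p)$ satisfies
\begin{equation}\label{amp}
\partial_tn+\big(\tfrac12\sigma r^2L|\phi|^2+cn\big)'=2\sigma r\Re(\bar p\theta)-m^2r^2N|\phi|^2 .
\end{equation}
The expression under the radial derivative is continuous at $r=1$. Define
\[
\rho=\frac1{a^2+b^2}\Big(a^2|\phi(a)|^2+b^2|\phi(b)|^2+2\int_a^bn\,dr\Big).
\]
Then $|\phi|^2=\rho\big(1+O(q|Q_0|)\big)$ and $n=O(q|Q_0|\rho)$. By \eqref{coef}, the quantities $\dot a$, $\dot b$, $c(t,a)$ and $c(t,b)$ are $O(q^2)$. Integrating \eqref{amp} over $[a,b]$ gives
\[
(a^2+b^2)\dot\rho=2\int_a^b\big(2\sigma r\Re(\bar p\theta)-m^2r^2N|\phi|^2\big)dr+O(q^3|Q_0|\rho).
\]
Now $2\sigma r\Re(\bar P_B\Theta_B)=\big((\omega r^2-r)^2-J^2\big)/(r^2F)$. We insert \eqref{prof} here and in \eqref{O}, and use $2M=\frac23+Q_0^2-f_0$. The result is
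\begin{equation}\label{slow}
\dot Q_0=-q^2\rho\,Q_0\big(J+O(\cE)\big),\quad\ \dot M=-q^2\rho\,Q_0^2\big(J\omega+O(\cE)\big),\quad\ \dot\rho=2q^2\rho\big(G+O(|Q_0|\cE)\big).
\end{equation}

The same computation applies to the linear equation $\dot y=\cA_By$, with $B$ frozen and no bound needed on $\phi_0$. For $y(0)=(0,1)$ we are in case (II) with $t_0=0$, and $\dot\rho=2q^2\rho(G+O(\cE))$. Hence, for small $q$, all black holes in a fixed neighbourhood of $B_i$ are unstable. By Proposition \ref{meagre}, case (I) occurs only for a meagre set of data.

\subsection{Integration of the slow equations}

After a further time independent of $q$, the error $\cE$ is so small that $Q_0$ decreases, and that $\rho$ increases whenever $B(t)$ is in a fixed neighbourhood of $B_i$. At that time $(M,Q_0,\rho)=(M_i,Q_i,0)+O(\delta+q)$. The first equation in \eqref{slow} keeps $Q_0$ positive. Take $Q_0$ as the independent variable:
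\[
\frac{dM}{dQ_0}=\omega Q_0+O(\cE),\qquad\frac{d\rho}{dQ_0}=-\frac{2G}{JQ_0}+O(\cE),\qquad\int\cE\,|dQ_0|=O(q).
\]
The function $G/Q$ is smooth on $\mathcal N$, because $G$ has a factor $Q^2$ in case (b). Gronwall's lemma gives
\begin{equation}\label{close}
|M-\bar M(Q_0)|+|\rho-\bar\rho(Q_0)|\le C(\delta+q).
\end{equation}

\emph{Case (a).} We have $\rho>0$, whereas $\bar\rho$ changes sign at its simple zero $Q_f$. So $Q_0\ge Q_f-C(\delta+q)$. The bounds \eqref{boot} are thus never saturated, and the solution is global. By \eqref{slow}, $\int\rho\,dt<\infty$ and $|\dot\rho|\le C\rho$, so $\rho\to0$. By \eqref{close}, $Q_\infty$ is within $O(\delta+q)$ of $Q_i$ or of $Q_f$. The first case is impossible, since $\rho$ increases near $B_i$. At $Q_f$ we have $d\bar\rho/dQ>0$, that is $G<0$. So $G(B_\infty)<0$, and $\rho$ decays exponentially.

\emph{Case (b).} Again \eqref{close} shows that \eqref{boot} is never saturated. The function $\rho$ increases while $Q_0$ is near $Q_i$, and afterwards it is bounded below by \eqref{close}. So $\inf\rho>0$, and $Q_0\to0$ exponentially. Then $\dot\phi_0=O(\lambda)$ decays exponentially, and \eqref{close} identifies $|\phi_\infty|^2$ and $M_\infty$.

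In both cases $\|p\|_1\le C|\lambda|$ decays exponentially, and Corollary \ref{up} completes the proof. \qed

\appendix
\section{Local theory}

We prove Proposition \ref{local}.

\paragraph{Existence and openness.} Write the system as $\partial_tp+c[x]p'=\mathcal G_1[x]$ and $\dot z=\mathcal G_2[x]$, where $z=(\phi_0,Q_0,f_0)$. By \eqref{R}, the maps $c,\mathcal G_1,\mathcal G_2$ are smooth and are Lipschitz on bounded sets for each norm $\|\cdot\|_k$, $k\ge0$. For $k\ge1$ their $k$-th norms are at most $C(\|x\|_{k-1})(1+\|x\|_k)$.

Let $\mathsf E$ be a Seeley extension operator \cite{Se} from $C^\infty(I_\pm)$ to functions supported in a fixed compact subset of $\R$. It is bounded for every $C^k$ norm. Consider extended states $\hat x=(\hat p^-,\hat p^+,z)$, where $\hat p^\pm$ are smooth on $\R$ with all derivatives bounded, and let $x=\mathsf R\hat x$ be the restriction to $I_\pm$. The system
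\[
\partial_t\hat p^\pm+\mathsf E\big(c[x]|_{I_\pm}\big)\,\partial_r\hat p^\pm=\mathsf E\big(\mathcal G_1[x]|_{I_\pm}\big),\qquad\dot z=\mathcal G_2[x]
\]
has no boundary. The usual iteration along characteristics is bounded in $C^1$ and contracts in $C^0$, in both time directions. Higher derivatives obey linear estimates. We obtain a local flow $\hat\Phi_t$ of homeomorphisms between open sets, and a solution lives as long as $\|x(t)\|_1$ is bounded.

The restriction solves \eqref{R}--\eqref{O}. In $\cD$ backward characteristics do not leave the zones, so forward solutions of \eqref{R}--\eqref{O} are unique. Thus $\Phi_t\mathsf R=\mathsf R\hat\Phi_t$. The map $\mathsf R$ is linear and has a continuous right inverse, so it is open. Hence $\Phi_t$ is continuous and open.

\paragraph{The field equations.} Differentiating with \eqref{R} and \eqref{E} shows successively that
\[
\theta/r-D_L\phi,\qquad LQ+\sigma qr\Im(\bar\phi\theta),\qquad N\big(L(rf)-\gamma rf\big)-2\sigma|\theta|^2
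\]
do not depend on $r$ in each zone. By \eqref{O} they vanish at $r=1^\pm$. This proves \eqref{S}, hence \eqref{ft} and the invariance of $\cD$.

Equations \eqref{R}, \eqref{E} and \eqref{S} are the Klein-Gordon and Maxwell equations and the $(t,r)$ components of the Einstein equations. The angular component follows from the Bianchi identity, since $dr\neq0$.

Finally, take double null coordinates equal to $t$ on $\Gamma$, and a Lorenz gauge. The field equations become semilinear wave equations in $1+1$ dimensions. The values prescribed at $r=1$ in \eqref{R} say that the Cauchy data induced on $\Gamma$ from the two sides agree; the transversal derivative of the conformal factor is fixed by Raychaudhuri's equation. So the solution is smooth across $\Gamma$ in these coordinates. \qed

\end{document}
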